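# On the Oldroyd-B and Lodge models for polymer fluids: a stability result for plane Couette flow at every Weissenberg number.

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves that plane Couette flow of an Oldroyd-B fluid between no-slip walls is nonlinearly and exponentially stable to small three-dimensional perturbations. The Weissenberg number and the viscosity ratio are arbitrary, and the Reynolds number is zero or small. The main step is to show that the inertialess problem has no neutral or growing mode. This holds for every bounded distribution of relaxation times, with or without solvent. The proof rests on an inversion formula for the memory operator and on a Gårding type inequality.

## 1. Introduction.

Polymer fluids can flow chaotically even when inertia is negligible. In plane Couette flow this transition is regarded as subcritical [13], on the premise that the laminar flow withstands small perturbations however elastic the fluid is. Here we prove that premise for the standard model of a polymer solution.

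Let $\Omega$ be the channel $-1<y<1$, with coordinates $(x_1,y,x_3)$. All fields are periodic in $x_1$ and $x_3$, with arbitrary periods. The Oldroyd-B equations with finitely many relaxation modes read

$$\mathcal R(u_t+u\cdot\nabla u)+\nabla\pi=\beta\Delta u+\operatorname{div}\sum_j\frac{\beta_j}{\lambda_j}C_j,\qquad \operatorname{div}u=0,\tag{1.1}$$

$$\partial_tC_j+u\cdot\nabla C_j-\nabla u\,C_j-C_j\nabla u^T=\frac{I-C_j}{\lambda_j},\tag{1.2}$$

$$u=\pm e_1\quad\text{for }y=\pm1.\tag{1.3}$$

Here $(\nabla u)_{il}=\partial_lu_i$, the $C_j$ are symmetric tensors, $\mathcal R\ge0$ is the Reynolds number, and the $\lambda_j>0$ are the Weissenberg numbers. The viscosity fractions $\beta,\beta_j>0$ add up to one. Plane Couette flow is the steady solution

$$U=ye_1,\qquad \bar C_j=I+\lambda_j(M+M^T)+2\lambda_j^2MM^T,\qquad M=e_1\otimes e_2.$$

For Newtonian fluids its stability is due to Romanov [19]. For the upper convected Maxwell fluid (one mode, $\beta=0$) without inertia, Gorodtsov and Leonov [7] solved the eigenvalue problem in closed form, and Renardy [15] proved that its two eigenvalues are stable. For $\beta>0$ the spectrum is much more complicated. Wilson, Renardy and Renardy [22] described its structure and found it stable in computations; see also Kupferman [11]. To our knowledge there is no proof for all parameters. The review [3, §2.2] records the linear stability of inertialess rectilinear flows as long believed but never proven. For plane Poiseuille flow the belief turned out to be false, at Weissenberg numbers of order $10^3$ and $\beta>0.99$ [10].

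The known nonlinear results have other restrictions. Guillopé and Saut [9] treat one-dimensional perturbations, and Renardy [17] treats low Weissenberg numbers. Binns and Wynn [1] allow perturbations of any size, for Weissenberg numbers below one and under a further condition on the parameters. The classical energy method is known to fail [5]. Renardy [16, 18] has also given criteria for deducing stability from the spectrum, but these take its location as a hypothesis. In this paper no restriction is placed on the $\lambda_j$ or on the viscosity fractions.

Our starting point is the method of Ciuperca, Heibig and Palade [4], who built on Brandon and Hrusa [2] to construct shear flows of Doi-Edwards and K-BKZ fluids near rest. They write the stress as a convolution with a totally monotone kernel and derive a Gårding inequality from its positivity. They then invert the convolution to reach the second space derivative. We carry out both operations on each streamline of the Couette flow. The inverse kernel is again totally monotone, and this yields an inequality across the critical layer (Lemma 4.3), which is the main new ingredient.

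The paper is arranged as follows.

Section 2 states the results and describes the stages of the proof.

Section 3 contains the Gårding inequality and the inversion formula.

In Section 4 we exclude neutral and growing modes and prove linear decay. The nonlinear result is proved in Section 5.

Section 6 describes the relaxation functions covered by the linear result, and the Appendix proves Lemma 4.3.

## 2. Setting of the problem and main results.

Set $v=u-U$ and $c=(C_j-\bar C_j)_j$. Define

$$(Lc)_j=\frac{c_j}{\lambda_j}-Mc_j-c_jM^T,\qquad(\mathcal BG)_j=G\bar C_j+\bar C_jG^T,\qquad\tau(c)=\sum_j\frac{\beta_j}{\lambda_j}c_j.$$

Then (1.1)-(1.3) becomes

$$\mathcal R\big(v_t+(U+v)\cdot\nabla v+Mv\big)+\nabla\pi=\beta\Delta v+\operatorname{div}\tau(c),\quad\operatorname{div}v=0,\quad v|_{y=\pm1}=0,\tag{2.1}$$

$$c_t+(U+v)\cdot\nabla c+Lc=\mathcal B\nabla v+\nabla v\,c+c\nabla v^T.\tag{2.2}$$

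For $\mathcal R=0$, (2.1) is a Stokes problem, whose solution we denote by $v=\mathcal Kc$.

**Theorem 2.1 (Main Result).** *Let $\beta,\beta_j,\lambda_j$ and the periods be given. There exist $\mathcal R_0,\varepsilon,\omega_0,K_0>0$ with the following property. Let $0\le\mathcal R\le\mathcal R_0$ and $c_0\in H^2(\Omega)$. Let $v_0\in H^2(\Omega)\cap H^1_0(\Omega)$ be divergence free, with $v_0=\mathcal Kc_0$ if $\mathcal R=0$. If $\|v_0\|_{H^2}+\|c_0\|_{H^2}\le\varepsilon$, then (2.1)-(2.2) has a unique global strong solution with these data, and*

$$\|v(t)\|_{H^2}+\|c(t)\|_{H^2}\le K_0e^{-\omega_0t}\big(\|v_0\|_{H^2}+\|c_0\|_{H^2}\big),\qquad t\ge0.$$

The class of strong solutions is specified in Proposition 5.1.

Next we linearize, take $\mathcal R=0$, and look for solutions proportional to $e^{\sigma t+i\xi\cdot x}$, with $\xi=(\xi_1,0,\xi_3)$ and $\operatorname{Re}\sigma\ge0$. Put

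$$z=\sigma+i\xi_1y,\qquad\Delta=\partial_y^2-|\xi|^2,\qquad\Delta_\lambda=\Delta+2i\lambda\xi_1\partial_y-2\lambda^2\xi_1^2.$$

Equation (2.2) becomes $(z+L)c=\mathcal B\nabla v$. When we take the divergence, the term $i\xi_1c_je_2$ produced by $\partial_yz$ cancels with $\operatorname{div}(c_jM^T)$. Hence

$$(z+\lambda_j^{-1}-M)\operatorname{div}c_j=\Delta_{\lambda_j}v.$$

Let $\mu=\beta\delta_0+\sum_j\beta_j\delta_{\lambda_j}$. Since $M^2=0$, we are left with

$$Pv+(P_1v_2)e_1=\nabla\pi,\qquad\operatorname{div}v=0,\qquad v(\pm1)=0,\tag{2.3}$$

where

$$P\psi=\int\frac{\Delta_\lambda\psi}{1+\lambda z}\,d\mu(\lambda),\qquad P_1\psi=\int\frac{\lambda\,\Delta_\lambda\psi}{(1+\lambda z)^2}\,d\mu(\lambda).$$

This problem makes sense for more general measures. We use two hypotheses:

$(\mu_1)$. $\mu$ is a probability measure on a bounded interval $[0,\Lambda]$, and $W:=\int\lambda\,d\mu>0$.

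$(\mu_2)$. In addition, $\mu$ has finite support and $\beta=\mu(\{0\})>0$. This is the case of (1.1)-(1.2).

**Theorem 2.2.** *Assume $(\mu_1)$. For every real $\xi$ and every $\sigma$ with $\operatorname{Re}\sigma\ge0$, the only solution $v\in H_0^1(-1,1)$ of (2.3) is $v=0$.*

**Remark 2.1.** The constants in Theorem 2.1 depend on the parameters and are not explicit. The theorem is therefore compatible with finite amplitude instability. We make no claim for large $\mathcal R$, nor about nonlinear stability when $\beta=0$.

The proof goes as follows. The normal velocity satisfies $\Delta Pv_2=0$ with clamped boundary conditions. After the memory operator is inverted, an eigenfunction gives a solution $f$ of a second order equation which is tangent to one harmonic function at both walls. For a neutral mode, two quadratic expressions in $(f,f')$ show that this is impossible. Shrinking the channel then excludes growing modes.

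The Gårding inequality reduces a resolvent bound uniform in $\xi$ to the absence of neutral modes on intervals, half-lines and the line. This gives decay of the tangential derivatives, and a second inversion gives decay of the normal ones. Finally, a change of variables close to the identity removes the term $v\cdot\nabla c$, which would otherwise cost a derivative.

## 3. Preliminaries.

We write $\|\cdot\|$ for the $L^2$ norm. For $m=0,1,2$ we use the Stokes estimate [21]

$$\|v\|_{H^{m+1}}+\|\pi\|_{H^m}\le C\big(\|\nabla\pi-\beta\Delta v\|_{H^{m-1}}+\|\operatorname{div}v\|_{H^m}\big),\tag{3.1}$$

valid when $v$ vanishes on the walls and $\pi$ has mean zero. The Laplace transform of the relaxation kernel, solvent included, is

$$\eta(z)=\int\frac{d\mu(\lambda)}{1+\lambda z}.$$

It is analytic, with positive real part, for $\operatorname{Re}z>-1/\Lambda$. Under $(\mu_2)$ one has $\operatorname{Re}\eta\ge\beta$ there.

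**Lemma 3.1.** *Let $v\in H^1_0(-1,1)$ be divergence free, with $Pv+(P_1v_2)e_1+F=\nabla\pi$. Let $e$ be a unit vector orthogonal to $\xi$ and $e_2$. Then $v_2\in H_0^2$ and*

$$\Delta Pv_2=i(\xi\cdot F)'+|\xi|^2F_2,\qquad i\xi\cdot v=-v_2',\qquad P(v\cdot e)=-F\cdot e-(e\cdot e_1)P_1v_2.\tag{3.2}$$

*Proof.* Since $\partial_yP=P\partial_y-i\xi_1P_1$, the field $Pv+(P_1v_2)e_1$ is divergence free. Thus $\Delta\pi=\operatorname{div}F$, and applying $\Delta$ to the second component gives the first equation. The second is the incompressibility condition, and it shows that $v_2'\in H_0^1$. The third is the component along $e$. ∎

We equip $H_0^1$ and $H_0^2$ with the norms

$$\|\psi\|_1^2=\|\psi'\|^2+|\xi|^2\|\psi\|^2,\qquad\|\psi\|_2^2=\|\Delta\psi\|^2=\|\psi'\|_1^2+|\xi|^2\|\psi\|_1^2,$$

and denote the dual norms by $\|\cdot\|_{-m}$. Set $T_1=-P$, $T_2=\Delta P$, $D_1\psi=|\psi|$ and $D_2\psi=|\psi'|+|\xi||\psi|$.

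**Lemma 3.2 (Gårding type inequality).** *Assume $(\mu_2)$. For $m=1,2$, $\operatorname{Re}\sigma\ge0$ and $\psi\in H_0^m(-1,1)$,*

$$\operatorname{Re}\langle T_m\psi,\psi\rangle\ge\beta\|\psi\|_m^2-C|\xi_1|\,\|\psi\|_m\Big\|\frac{D_m\psi}{1+|z|}\Big\|,\tag{3.3}$$

*with $C$ independent of $\sigma$ and $\xi$.*

*Proof.* We have $P=\eta\Delta+2i\xi_1\eta_1\partial_y-2\xi_1^2\eta_2$, where $\eta_l=\int\lambda^l(1+\lambda z)^{-1}d\mu$. Since $|\lambda/(1+\lambda z)|\le\min(\Lambda,1/|z|)$, the functions $\eta_1,\eta_2$ and $d\eta/dz$ are bounded by $C/(1+|z|)$. For $m=2$, insert this in $\int P\psi\,\overline{\Delta\psi}$. For $m=1$, first integrate by parts in $-\int\eta\psi''\bar\psi$. In both cases use $\operatorname{Re}\eta\ge\beta$. ∎

When $\xi_1\neq0$, we take $W\operatorname{Im}z$ as the new variable $y$, and replace $\lambda$ by $\lambda/W$ and $z$ by $Wz$. Up to the common factor $W^2\xi_1^2$ in $\Delta$, $\Delta_\lambda$ and $P$, we then have

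$$z=s+iy,\quad\Delta=\partial_y^2-k^2,\quad\Delta_\lambda=\Delta+2i\lambda\partial_y-2\lambda^2,\quad\int\lambda\,d\mu=1,\tag{3.4}$$

with $s=W\operatorname{Re}\sigma\ge0$ and $k=|\xi|/(W|\xi_1|)>0$. This normalization is in force until the end of §4.3, and in the Appendix. We put $\kappa^2=1+k^2$, and call a combination of $e^{\pm ky}$ *harmonic*.

Part (i) of the next theorem is the classical duality between relaxation and creep; see [20, Chapter 7].

**Theorem 3.1 (Inversion).** *Assume $(\mu_1)$ and (3.4).*

*(i) There is a probability measure $\nu$ on $[0,\Lambda]$ such that*

$$\frac1{\eta(z)}=1+z\rho(z),\qquad\rho(z)=\int\frac{d\nu(b)}{1+bz}.$$

*(ii) For every $f$, one has $P(zf)=z\eta\,\Delta f+2i(f'+if)$.*

*(iii) One has $P\varphi=0$ if and only if $g=\varphi\exp\big(i\int_0^y\rho(s+iy')\,dy'\big)$ satisfies*

$$g''=(k^2+V)g,\tag{3.5}$$

*where $V$, given in (3.7) below, is smooth and $\operatorname{Re}V\ge0$.*

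*Proof.* (i) The function $\Phi=z\eta$ satisfies

$$\operatorname{Im}\Phi(z)=\operatorname{Im}z\int|1+\lambda z|^{-2}d\mu.\tag{3.6}$$

Suppose first that $\mu$ has finite support. By (3.6), the rational function $1/\Phi$ has only real simple poles, with positive residues. One is at $0$, with residue $1$. The others lie in $(-\infty,-1/\Lambda]$, and $1/\Phi$ has a finite nonnegative limit at $+\infty$. Partial fractions give the formula, with $\nu$ of mass $\rho(0)=-\eta'(0)=1$.

In general, approximate $\mu$ weakly by finitely supported probability measures of mean one, and take a weak limit of the corresponding $\nu$.

(ii) We have $\eta_1=(1-\eta)/z=\eta\rho$ and $\eta_2=(1-\eta_1)/z=\eta\,(\rho+(1-\rho)/z)$. Hence

$$\frac{P\varphi}{\eta}=\Delta\varphi+2i\rho\varphi'-2\Big(\rho+\frac{1-\rho}z\Big)\varphi.$$

Now substitute $\varphi=zf$.

(iii) Put $\rho_b=(1+bz)^{-1}$. The last formula gives (3.5) with

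$$V=2\rho-\rho^2+2\frac{1-\rho}z-\frac{d\rho}{dz}=1-(1-\rho)^2+\int b\,(2\rho_b+\rho_b^2)\,d\nu(b).\tag{3.7}$$

For $\operatorname{Re}z\ge0$ one has $|1-\rho_b|\le1$ and $\operatorname{Re}\rho_b\ge|\rho_b|^2$. Therefore $\operatorname{Re}V\ge0$. ∎

## 4. The linearized problem and estimates.

### 4.1. The second order equation.

**Lemma 4.1.** *If $g$ solves (3.5), then $|g|''\ge k^2|g|$ in the sense of distributions. Moreover, let $I$ be an open interval, and suppose that $I$ is bounded or $s=0$. If $\psi\in H_0^1(I)$ and $P\psi=0$, then $\psi=0$.*

*Proof.* Let $r=|g|\not\equiv0$. Where $r>0$,

$$rr''=\operatorname{Re}(\bar gg'')+|g'|^2-r'^2\ge k^2r^2.$$

The zeros of $g$ are simple, and $r'$ jumps upwards there. This proves the first claim.

For the second, let $g$ correspond to $\psi$. It vanishes at the finite ends of $I$. At an infinite end $r=o(e^{k|y|})$, because $\psi$ is bounded and $\operatorname{Im}\rho(iy)\to0$. The maximum principle gives $r\le\epsilon\cosh ky$ for every $\epsilon>0$. ∎

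In the rest of §4.1, and in §4.2, we take $s=0$. Write $J=1/z+\rho=\alpha-i\gamma$, so that

$$\alpha(y)=\int\frac{d\nu(b)}{1+b^2y^2},\qquad\gamma(y)=\frac1y+\int\frac{by\,d\nu(b)}{1+b^2y^2}.$$

Let $E(y)=y^2\exp\big(-2\int_0^y\operatorname{Im}\rho\big)$. This function is even and $E'=2\gamma E$. On $y>0$,

$$0\le\alpha\le1,\qquad\alpha\text{ is nonincreasing},\qquad\gamma\ge1/y.\tag{4.1}$$

Let $\mathcal S$ be the two-dimensional space of functions $f=\varphi/z$ with $P\varphi=0$ on $\mathbb R$. For $y\ne0$ they satisfy

$$f''=k^2f-2(\gamma+i\alpha)(f'+if).\tag{4.2}$$

With $g$ as in Theorem 3.1, we use $(g_0,g_1)=(g(0),g'(0))$ as coordinates on $\mathcal S$. For each $y\neq0$ define real valued Hermitian forms $d,p,q,w$ on $\mathcal S$ by

$$d=E|f|^2=|g|^2,\quad p-iq=E\bar ff'=\bar g(g'-iJg),\quad w=E|f'|^2=|g'-iJg|^2.\tag{4.3}$$

By (4.2) they solve the linear system

$$\begin{aligned}d'&=2p+2\gamma d,&\qquad p'&=w+k^2d+2\alpha(d-q),\\ q'&=2\alpha p+2\gamma d,&w'&=2k^2p+4\alpha p+4\gamma q-2\gamma w.\end{aligned}\tag{4.4}$$

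The reflection $f^\sharp(y)=\overline{f(-y)}$ commutes with $P$ and preserves $\mathcal S$. It sends $g$ to $g^\sharp$, hence $(g_0,g_1)$ to $(\bar g_0,-\bar g_1)$. Put $\Gamma[f]=\operatorname{Re}(\bar g_0g_1)$. Every Hermitian form on $\mathcal S$ can be written uniquely as

$$Q=Q_1|g_0|^2+Q_2|g_1|^2+Q_3\operatorname{Im}(\bar g_0g_1)+Q^o\,\Gamma,\tag{4.5}$$

with real coefficients. We call $Q^o$ its *odd coefficient*, since $Q[f]-Q[f^\sharp]=2Q^o\,\Gamma[f]$.

The first of our two quadratic expressions is

$$N[f]=\kappa^2|f|^2-|f'+if|^2.$$

It is constant in $y$ for harmonic functions, and zero for $e^{-ky}$. On $\mathcal S$ we have $EN=k^2d-w+2q$, and (4.4) gives

$$N'=4\gamma|f'+if|^2,\qquad(E^2N)'=2\kappa^2E'd.\tag{4.6}$$

By (4.3), $E^2N\to-|g_0|^2$ as $y\to0$ from either side.

**Lemma 4.2.** *(i) $(d^o)'(y)\ge2$ and $d^o(y)\ge2y$ for $y>0$.*

*(ii) If $0\neq f\in\mathcal S$, then $N[f]$ is strictly increasing on $(0,\infty)$.*

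*(iii) If $\Gamma[f]>0$, then $N[f](a)>N[f](-a)$ for every $a>0$.*

*Proof.* (i) For every solution, $|g(y)|^2-|g(-y)|^2=d^o(y)\,(|g|^2)'(0)$. Differentiate this identity. Then fix $y>0$ and choose $g\not\equiv0$ with $g(-y)=0$. Since $r=|g|$ is convex, $r(y)\ge2r(0)>0$ and $r'(y)\ge r'(0)>0$. Thus

$$(d^o)'(y)=\frac{r(y)r'(y)}{r(0)r'(0)}\ge2.$$

Also $d^o(0)=0$.

(ii) Use (4.6). The function $f'+if$ cannot vanish on an interval, because $e^{-iy}$ does not solve (4.2).

(iii) Integrating (4.6) gives

$$E(a)^2\big(N(a)-N(-a)\big)=4\kappa^2\,\Gamma[f]\int_0^aE'd^o>0.\qquad∎$$

The second expression is

$$\Theta[f](y)=\frac{\sinh2ky}{2k}\,(w+k^2d)-p\cosh2ky.$$

For $h$ harmonic, $X=\operatorname{Re}(\bar hh')$ satisfies $X'=|h'|^2+k^2|h|^2$ and $X''=4k^2X$. Consequently, if $h$ has the same value and derivative as $f$ at the point $y$, then

$$\Theta[f](y)=-E(y)\operatorname{Re}(\bar hh')(0).\tag{4.7}$$

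**Lemma 4.3.** *For $0\ne f\in\mathcal S$ and $y>0$, one has $\Theta[f](y)>\Gamma[f]$.*

The proof is given in the Appendix.

### 4.2. Neutral modes.

**Proposition 4.1.** *Let $s=0$ and $I=(y_1,y_2)$, with $-\infty\le y_1<y_2\le\infty$. If $\psi\in H_0^2(I)$ and $\Delta P\psi=0$, then $\psi=0$.*

*Proof.* The function $P\psi$ is harmonic and belongs to $L^2(I)$. In particular $\psi$ is smooth up to the finite ends of $I$. If $I=\mathbb R$, then $P\psi=0$ and Lemma 4.1 applies. Otherwise, after a reflection, we may assume that $y_1$ is finite and $y_2\ge|y_1|$.

The operator $h\mapsto2i(h'+ih)$ multiplies $e^{\pm ky}$ by $2(\pm ik-1)\neq0$. By Theorem 3.1 (ii), there is therefore a harmonic $h\in L^2(I)$ with $P(\psi+zh)=0$. Hence

$$f=h+\psi/z$$

extends to an element of $\mathcal S$. It has the same Cauchy data as $h$ at each finite nonzero end of $I$. If $y_2=\infty$, then $h$ is a multiple of $e^{-ky}$ and $f,f'\to0$. In either case

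$$N[f](y_2)=N[h].\tag{4.8}$$

Suppose $f=0$. If $y_2<\infty$, then $h$ has zero Cauchy data there. If $y_2=\infty$, then $\psi=-zh$ is a multiple of $ye^{-ky}$ with a double zero. In both cases $h=0$ and $\psi=0$. We now assume $f\neq0$ and reach a contradiction.

**Case 1: $y_1>0$.** Then $N[f](y_1)=N[h]$, which contradicts (4.8) and Lemma 4.2 (ii).

**Case 2: $y_1=0$.** Then $f$ is smooth up to $0$ and $f(0)=h(0)$. Theorem 3.1 (ii) gives $f'(0)+if(0)=0$. Thus $N[f](0_+)=\kappa^2|h(0)|^2\ge N[h]$, with the same contradiction.

**Case 3: $y_1=-a<0$.** Put $X_0=\operatorname{Re}(\bar hh')(0)$. Lemma 4.3 and (4.7), applied to $f^\sharp$ and $h^\sharp$ at the point $a$, give

$$E(a)X_0>-\Gamma[f].\tag{4.9}$$

If $y_2=\infty$, then $X_0=-k|h(0)|^2\le0$. If $y_2<\infty$, Lemma 4.3 also gives $-E(y_2)X_0>\Gamma[f]$. Adding this to (4.9) yields $(E(a)-E(y_2))X_0>0$. Since $a\le y_2$ and $E$ increases, this forces $a<y_2$ and $X_0<0$.

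In both situations (4.9) shows that $\Gamma[f]>0$. Lemma 4.2 now gives

$$N[h]=N[f](-a)<N[f](a)<N[f](y_2)=N[h],$$

which is impossible. ∎

### 4.3. Growing modes.

**Proposition 4.2.** *Let $I$ be bounded and $s\ge0$. If $\psi\in H_0^2(I)$ and $\Delta P\psi=0$, then $\psi=0$.*

*Proof.* After a translation, $I=(-\ell_0,\ell_0)$ and $z=\zeta+iy$ with $\operatorname{Re}\zeta\ge0$. We keep $k$ and $\mu$ fixed and consider the problem on $(-\ell,\ell)$, for $0<\ell\le\ell_0$.

The equation is a regular fourth order ODE. Its eigenvalues $\zeta$ are the zeros of a boundary determinant, which is jointly continuous in $(\zeta,\ell)$ and analytic for $\operatorname{Re}\zeta>-1/\Lambda$. By Proposition 4.1 there is none on the imaginary axis.

Let $\operatorname{Re}\zeta=s>0$, let $\psi$ be an eigenfunction, and put $\chi=\psi/z\in H^2_0$. Then

$$0=\int P\psi\,\overline{\Delta\chi}=\int\Phi(z)|\Delta\chi|^2+\frac1{2\pi}\int_{\mathbb R}2(\omega+1)(\omega^2+k^2)|\hat\chi(\omega)|^2d\omega.$$

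The last term is real, so (3.6) gives $|\operatorname{Im}\zeta|<\ell$. It is also at least $-\frac12\|\Delta\chi\|^2$, because $2(\omega+1)\ge-\omega^2/2$. On the other hand, by Jensen's inequality,

$$\operatorname{Re}\Phi(z)\ge\int\frac{s\,d\mu}{1+\lambda s}\ge\frac s{1+s}.$$

Hence $s\le1$.

By the argument principle, the number of eigenvalues in the rectangle $0<\operatorname{Re}\zeta<2$, $|\operatorname{Im}\zeta|<\ell_0+1$ is independent of $\ell$. For such $\zeta$ the variable $z$ stays in a compact set, on which $\operatorname{Re}\eta\ge\eta_*>0$. Poincaré's inequality gives

$$\operatorname{Re}\int P\psi\,\overline{\Delta\psi}\ge(\eta_*-C\ell)\|\Delta\psi\|^2.$$

The number is therefore zero for small $\ell$, and so for $\ell=\ell_0$. ∎

*Proof of Theorem 2.2.* Apply Lemma 3.1 with $F=0$. If $\xi_1=0$, then $P=\eta(\sigma)\Delta$, and $T_1,T_2$ are injective. If $\xi_1\ne0$, they are injective by Lemma 4.1 and Proposition 4.2. The three equations (3.2) give in turn $v_2=0$, $\xi\cdot v=0$ and $v\cdot e=0$. ∎

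### 4.4. Estimates uniform in the wave vector.

We return to the original variables and assume $(\mu_2)$ until the end of Section 5.

**Lemma 4.4.** *For $m=1,2$ one has $\|\psi\|_m\le C\|T_m\psi\|_{-m}$ on $H^m_0(-1,1)$, with $C$ independent of $\xi$ and of $\sigma$ in $\operatorname{Re}\sigma\ge0$.*

*Proof.* By Poincaré's inequality, $\|D_m\psi\|\le C\|\psi\|_m/(1+|\xi|)$. By (3.3) there is therefore $\epsilon_0>0$ such that $T_m$ is coercive, with constant $\beta/2$, whenever

$$|\xi_1|\le\epsilon_0(1+|\xi|)\qquad\text{or}\qquad\min_{|y|\le1}|z|\ge1/\epsilon_0.\tag{4.10}$$

**Step 1.** Suppose that the estimate fails along a sequence with $\operatorname{Re}\sigma_n=0$. By (4.10) we may assume $|\xi_1|>\epsilon_0(1+|\xi|)$ along it. Pass to the variables (3.4), which leaves the ratio $\|T_m\psi\|_{-m}/\|\psi\|_m$ unchanged. We obtain intervals $I_n$, numbers $k_n\in[1/W,1/(W\epsilon_0)]$ and functions $\psi_n\in H_0^m(I_n)$ with

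$$\|\psi_n\|_m=1,\qquad\|T_m\psi_n\|_{-m}\to0.$$

Inequality (3.3) shows that $\|(1+|y|)^{-1}D_m\psi_n\|$ stays away from zero.

Extend $\psi_n$ by zero. Along a subsequence $k_n\to k>0$, the ends of $I_n$ converge in $[-\infty,\infty]$, and $\psi_n\rightharpoonup\psi$ in $H^m(\mathbb R)$. By Rellich's theorem and the decay of the weight, $\psi\ne0$. The limit interval $I$ is thus nonempty, $\psi\in H_0^m(I)$, and $T_m\psi=0$ in $I$. This contradicts Lemma 4.1 or Proposition 4.1.

**Step 2.** Fix $\xi$. By (3.3), $T_m(\sigma):H_0^m\to H^{-m}$ is Fredholm of index zero. It is injective for $\operatorname{Re}\sigma\ge0$, by §4.3. Its inverse is thus analytic on this closed half-plane, and bounded there by the second condition in (4.10). By the Phragmén-Lindelöf principle, its norm is at most its supremum on the imaginary axis. Step 1 bounds that supremum independently of $\xi$. ∎

The linearized inertialess equation is $c_t=\mathcal Ac$, where

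$$\mathcal A=-y\partial_1-L+\mathcal B\nabla\mathcal K.$$

By (3.1), $\mathcal A$ is a bounded perturbation of $-y\partial_1$ on $H^m(\Omega)$ for $m=0,1,2$. It therefore generates a strongly continuous group on these spaces.

**Lemma 4.5.** *The group $e^{t\mathcal A}$ decays exponentially on $L^2(\Omega)$ as $t\to+\infty$.*

*Proof.* Let $(\sigma-\mathcal A)c=G$ with $\operatorname{Re}\sigma\ge0$, and let $v=\mathcal Kc$. In each Fourier mode,

$$c=(z+L)^{-1}(G+\mathcal B\nabla v).$$

The eigenvalues of $L$ are the $1/\lambda_j$, so $(z+L)^{-1}$ is uniformly bounded. Lemma 3.1 applies with $F=\operatorname{div}\tau((z+L)^{-1}G)$, and $\|F\|_{-1}\le C\|G\|$. The first two equations of (3.2) and Lemma 4.4 give

$$|\xi|^2\|v_2\|_1^2+\|\xi\cdot v\|_1^2=\|v_2\|_2^2\le C|\xi|^2\|G\|^2.$$

In particular $v_2=0$ if $\xi=0$. An integration by parts shows that $\|P_1v_2\|_{-1}\le C\|v_2\|_1$. The third equation then gives $\|v\cdot e\|_1\le C\|G\|$. Thus $\|v\|_1\le C\|G\|$, and summing over the modes yields

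$$\|c\|\le C\|(\sigma-\mathcal A)c\|,\qquad\operatorname{Re}\sigma\ge0.$$

Large real $\sigma$ belong to the resolvent set. By connectedness so does the whole half-plane, and the resolvent is bounded there. On a Hilbert space this implies exponential decay, by the Gearhart-Prüss theorem [6, 14]. ∎

### 4.5. Normal derivatives.

**Proposition 4.3.** *There exist $K\ge1$ and $\omega>0$ such that $\|e^{t\mathcal A}c_0\|_{H^2}\le Ke^{-\omega t}\|c_0\|_{H^2}$ for $t\geq0$.*

*Proof.* Let $m\in\{1,2\}$ and assume exponential decay on $H^{m-1}$. Since $\partial_1$ and $\partial_3$ commute with $\mathcal A$, the quantity

$$\mathcal D(t)=\|c\|_{H^{m-1}}+\|\partial_1c\|_{H^{m-1}}+\|\partial_3c\|_{H^{m-1}}$$

decays exponentially. It remains to estimate $b=\partial_y^mc$, which satisfies

$$(\partial_t+y\partial_1+L)b=\mathcal B\nabla\partial_y^mv-m\,\partial_1\partial_y^{m-1}c.$$

For $i=1,3$, (3.1) gives $\|\partial_iv\|_{H^m}+\|\partial_i\pi\|_{H^{m-1}}\le C\mathcal D$. With $\operatorname{div}v=0$, this controls every entry of $\nabla\partial_y^mv$ except $\partial_y^{m+1}v_1$ and $\partial_y^{m+1}v_3$. For these the momentum equation gives

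$$\beta\,\partial_y^{m+1}v_i=-\tau(b)_{i2}+O_{L^2}(\mathcal D).$$

Hence $(\partial_t+y\partial_1)b=A_0b+O_{L^2}(\mathcal D)$, where $A_0$ is the constant matrix defined by

$$A_0b=-Lb+\mathcal B(\zeta\otimes e_2),\qquad\zeta_2=0,\qquad\beta\zeta_i=-\tau(b)_{i2}\quad(i=1,3).$$

Suppose $A_0b=zb$ with $\operatorname{Re}z\ge0$. We find first $(b_j)_{22}=0$, then $(b_j)_{i2}=\lambda_j\zeta_i/(1+\lambda_jz)$, and finally $\eta(z)\zeta=0$. As $\eta(z)\ne0$, we get $\zeta=0$ and then $b=0$.

So all eigenvalues of $A_0$ have negative real part. Transport by $y\partial_1$ is an isometry of $L^2$ and commutes with $A_0$. Duhamel's formula therefore gives exponential decay on $H^m$. Lemma 4.5 starts the induction. ∎

## 5. Proof of the main result.

We use the following standard local existence result.

**Proposition 5.1.** *For data as in Theorem 2.1, of any size, (2.1)-(2.2) has a unique solution on a maximal interval $[0,T^*)$ such that, for every $T<T^*$,*

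$$v,c\in C([0,T];H^2),\quad v\in L^2(0,T;H^3),\quad\mathcal Rv_t\in C([0,T];L^2)\cap L^2(0,T;H_0^1).$$

*If $\|v\|_{H^2}+\|c\|_{H^2}$ remains bounded, then $T^*=\infty$.*

Guillopé and Saut [8] prove this for fixed walls, by a fixed point which alternates a Stokes problem with a linear transport problem. Their argument applies here, because $U$ is smooth and tangent to the walls and the other new terms are linear and of lower order. For $\mathcal R=0$ one uses (3.1) in place of the nonstationary Stokes estimate.

Put $a=\mathcal Rv_t$, with $a=0$ if $\mathcal R=0$, and define

$$\mathcal E(t)=\|c(t)\|_{H^2}+\|a(t)\|,\qquad\mathcal E_*(t)=\sup_{[0,t]}\mathcal E.$$

Fix $T$ by $3Ke^{-\omega T}=1/4$. We work at times $t\le T$ up to which $\|v\|_{H^2}+\|c\|_{H^2}\le1$. All constants are independent of $\mathcal R$, which is assumed small.

**Step 1. Inertia.** Regard (2.1) as a stationary Stokes problem. We have $\|(U+v)\cdot\nabla v+Mv\|_{H^1}\le C\|v\|_{H^2}$. Estimate (3.1) and absorption give $\|v\|_{H^2}\le C\mathcal E$. Conversely, testing (2.1) with $a$ gives $\|a\|\le C(\|v\|_{H^2}+\|c\|_{H^1})$. So $\mathcal E$ is equivalent to $\|v\|_{H^2}+\|c\|_{H^2}$. Also, by (3.1),

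$$\|v-\mathcal Kc\|_{H^3}\le C\big(\|\nabla a\|+\mathcal R\,\mathcal E\big).\tag{5.1}$$

For $\mathcal R>0$, differentiating (2.1) in time gives

$$\mathcal R\big(a_t+(U+v)\cdot\nabla a+a\cdot\nabla v+Ma\big)+\mathcal R\nabla\pi_t=\beta\Delta a+\mathcal R\operatorname{div}\tau(c_t).$$

By (2.2), $\|c_t\|\le C\mathcal E$. Testing with $a$, and absorbing the terms bounded by $C\mathcal R\|\nabla a\|^2$, we obtain

$$\mathcal R\frac d{dt}\|a\|^2+\beta\|\nabla a\|^2\le C\mathcal R^2\mathcal E^2.$$

With Poincaré's inequality and (5.1), this gives, for small $\mathcal R$,

$$\|a(t)\|\le e^{-\omega t}\|a(0)\|+C\mathcal R\,\mathcal E_*,\qquad\int_0^t\|v-\mathcal Kc\|_{H^3}\le C\sqrt{\mathcal R}\,\mathcal E_*,\qquad\int_0^t\|v\|_{H^3}\le C\mathcal E_*.\tag{5.2}$$

These bounds also hold for $\mathcal R=0$.

**Step 2. Change of variables.** Let $\phi_t$ and $\phi_t^0$ be the flows of $U+v$ and $U$. The map $X=\phi_t\circ(\phi_t^0)^{-1}$ preserves volume and fixes the walls. The periodic field $Y=X-\mathrm{id}$ solves

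$$(\partial_t+y\partial_1)Y=MY+v\circ X,\qquad Y(0)=0.$$

While $\|Y\|_{H^3}\le1$, we have $\|v\circ X\|_{H^3}\le C\|v\|_{H^3}$. For small $\mathcal E_*$, Gronwall's lemma and (5.2) thus give $\|Y\|_{H^3}\le C\mathcal E_*$. Composition with $X$ then changes $H^2$ norms by a factor between $1/2$ and $2$.

The function $\tilde c=c\circ X$ satisfies $\tilde c_t=\mathcal A\tilde c+G_1+G_2$, where

$$G_1=\mathcal B\big[(\nabla\mathcal Kc)\circ X-\nabla\mathcal K\tilde c\big],\qquad G_2=\big[\mathcal B\nabla(v-\mathcal Kc)+\nabla v\,c+c\nabla v^T\big]\circ X.$$

Since $H^2(\Omega)$ is an algebra, (5.2) gives

$$\int_0^t\|G_2\|_{H^2}\le C(\sqrt{\mathcal R}+\mathcal E_*)\mathcal E_*.$$

To bound $G_1$, let $\tilde V$ and $\tilde\pi$ be the compositions with $X$ of $\mathcal Kc$ and of its pressure. Put $Z=(\nabla X)^{-1}$, so that $(\nabla\mathcal Kc)\circ X=\nabla\tilde VZ$ and $\|Z-I\|_{H^2}\le C\mathcal E_*$. By Piola's identity,

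$$\operatorname{div}\big[(\beta\nabla\tilde VZ-\tilde\pi I+\tau(\tilde c))Z^T\big]=0,\qquad\operatorname{tr}(\nabla\tilde VZ)=0.$$

Moreover $\|\tilde V\|_{H^3}+\|\tilde\pi\|_{H^2}\le C\mathcal E_*$. Hence $\tilde V-\mathcal K\tilde c$ solves a Stokes problem whose force is $O(\mathcal E_*^2)$ in $H^1$ and whose divergence is $O(\mathcal E_*^2)$ in $H^2$. By (3.1), $\|G_1\|_{H^2}\le C\mathcal E_*^2$.

**Step 3. Smallness.** Duhamel's formula, Proposition 4.3 and (5.2) now give

$$\mathcal E(t)\le3Ke^{-\omega t}\mathcal E(0)+C_1\big(\sqrt{\mathcal R}+\mathcal E_*(t)\big)\mathcal E_*(t)\tag{5.3}$$

for $t\le T$, as long as $\mathcal E_*(t)\le\varepsilon_1$. Here $\varepsilon_1$ is fixed so small that Step 2 applies and $\|v\|_{H^2}+\|c\|_{H^2}\le1/2$.

Choose $\mathcal R_0$ and $\varepsilon_2$ small enough that

$$6K\varepsilon_2\le\varepsilon_1,\qquad6KC_1\big(\sqrt{\mathcal R_0}+6K\varepsilon_2\big)\le\tfrac14.$$

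Let $0<\mathcal E(0)\le\varepsilon_2$. As long as $\mathcal E_*(t)\le6K\mathcal E(0)$, inequality (5.3) yields

$$\mathcal E(t)\le\big(3Ke^{-\omega t}+\tfrac14\big)\mathcal E(0)\le4K\mathcal E(0).$$

By continuity and Proposition 5.1, the solution exists on $[0,T]$ and satisfies this bound there. In particular $\mathcal E(T)\le\mathcal E(0)/2$. Repeating the argument on $[nT,(n+1)T]$ proves Theorem 2.1, with $\omega_0=(\log2)/T$. ∎

## 6. Totally monotone relaxation functions covered by Theorem 2.2.

Lodge's rubberlike liquid [12] is the K-BKZ fluid with polymer stress

$$-\int_0^\infty a'(s)\big(B(t,s)-I\big)\,ds.$$

Here $a$ is the relaxation function and $B(t,s)$ is the Finger tensor of the deformation from time $t-s$ to time $t$. We allow a solvent viscosity $\beta\ge0$. Suppose that

$$a(t)=\int_{[r_0,\infty)}e^{-rt}\,dm(r),\qquad r_0>0,\qquad0<\int\frac{dm(r)}r<\infty,$$

with $m$ a positive measure.

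The tensor $C_\lambda=\lambda^{-1}\int_0^\infty e^{-s/\lambda}B(t,s)\,ds$ solves (1.2) with relaxation time $\lambda$, and the stress equals $\int(C_{1/r}-I)\,dm(r)$. The computation of Section 2 therefore leads to (2.3). Up to normalization, $\mu$ is $\beta\delta_0$ plus the image of $r^{-1}dm$ under $r\mapsto1/r$. This measure satisfies $(\mu_1)$, and a change of shear rate only dilates it. Hence inertialess Couette flow of any such liquid has no neutral or growing mode, at any shear rate.

**Remark 6.1.** This class contains the Doi-Edwards relaxation function $\sum_n(2n+1)^{-2}e^{-(2n+1)^2t}$. It also contains the Rouse function $\sum_{n\ge1}e^{-n^2t}$, which is unbounded at $0$. The strain measure is always that of Lodge: the Doi-Edwards strain function of [4] is not covered.

## 7. Appendix.

We prove Lemma 4.3, in the notation of §4.1. The main point is the following inequality for the odd coefficient of $\Theta$.

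**Lemma 7.1.** *One has $\Theta^o(y)>1$ for every $y>0$.*

*Proof.* The system (4.4) is linear, so the odd coefficients satisfy it too. In this proof $d,p,q,w,\Theta$ denote these coefficients. Put

$$\theta=d-q,\qquad n=k^2d-w+2q.$$

Thus $n$ is the odd coefficient of $EN$.

**Step 1. Behaviour at the origin.** Evaluate (4.3) on the solutions with $(g_0,g_1)=(1,\pm1)$ and take half the difference. As $y\to0_+$ we find

$$d=2y+O(y^3),\qquad p\to-1,\qquad q\to0.$$

Also $En\to0$, since the form $-|g_0|^2$ has odd coefficient zero. By (4.4) and (4.6),

$$\theta'=2(1-\alpha)p=(1-\alpha)\Big(d'-\frac{E'}Ed\Big),\qquad n=\frac{2\kappa^2}E\int_0^yE'd.\tag{7.1}$$

Define $A=w+k^2d+2\theta=2\kappa^2d-n$. An integration by parts and Lemma 4.2 (i) give

$$A(y)=2\kappa^2\int_0^yx(t)\,d'(t)\,dt\ge0,\qquad x(t)=\frac{E(t)}{E(y)}.\tag{7.2}$$

In particular $A\to0$ and $w\to0$ at the origin. Hence $\Theta(0_+)=1$.

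**Step 2. The function $p$ is nondecreasing.** By (4.1), $1-\alpha$ is nonnegative and nondecreasing. Since $d'\ge0$, Fubini's theorem gives

$$\int_0^y(1-\alpha)\frac{E'}Ed=\int_0^yd'(t)\Big(\int_t^y(1-\alpha)\frac{E'}E\Big)dt\ge-\int_0^y(1-\alpha(t))\,d'(t)\log x(t)\,dt.$$

Using (7.1) and $1+\log x\le x$, we deduce

$$\theta(y)\le\int_0^y(1-\alpha)(1+\log x)\,d'\,dt\le\int_0^yx\,d'\,dt.$$

By (7.2), this says that $B:=A-2\kappa^2\theta\ge0$. Now (4.4) gives

$$p'=B+2(k^2+\alpha)\theta=\frac{(k^2+\alpha)A+(1-\alpha)B}{\kappa^2}\ge0.\tag{7.3}$$

In particular $p\ge-1$.

**Step 3. The function $\Theta$ is increasing.** Put

$$\mathsf s=\frac{\sinh2ky}k,\qquad\mathsf c=\cosh2ky,\qquad Z=\mathsf sp-\mathsf c\theta.$$

Then $\mathsf s'=2\mathsf c$ and $\mathsf c'=2k^2\mathsf s$. From (4.4), (7.1) and (7.3) we obtain

$$\Theta'=\mathsf s\gamma n+2\alpha Z,\qquad Z'=2\alpha\mathsf cp+\mathsf s(B+2\alpha\theta).\tag{7.4}$$

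Let $y_*=\sup\{y>0:p(y)\le0\}\in(0,\infty]$.

For $0<y\le y_*$ we have $-1\le p\le0$ and $\theta\le0$, so $Z\ge-\mathsf s$. Moreover $(d/E)'=2p/E\le0$, so $d(t)\ge E(t)d(y)/E(y)$ for $t\le y$. Then (7.1) gives $n\ge\kappa^2d$. Since $d\ge2y$ and $\gamma\ge1/y$, we get $\gamma n\ge2\kappa^2$. Therefore

$$\Theta'\ge2(\kappa^2-\alpha)\,\mathsf s\ge2k^2\mathsf s>0.$$

For $y>y_*$ we have $p>0$, so $\theta$ is nondecreasing, starting from $\theta(y_*)\le0$. As long as $\theta\le0$, clearly $Z\ge0$. Once $\theta\ge0$, (7.4) gives $Z'\ge0$. Thus $Z\ge0$ on $(y_*,\infty)$, and there $\Theta'\ge\mathsf s\gamma n>0$.

Together with $\Theta(0_+)=1$, this proves the lemma. ∎

*Proof of Lemma 4.3.* In the variables $\big(g(y),\,g'(y)-iJg(y)\big)$, the Hermitian form $\Theta[\cdot](y)$ has determinant

$$\frac{k^2\mathsf s^2-\mathsf c^2}4=-\frac14.$$

The Wronskian of (3.5) is constant, so the passage to the variables $(g_0,g_1)$ has determinant one. In these variables the form (4.5) has determinant $Q_1Q_2-\frac14\big(Q_3^2+(Q^o)^2\big)$. Subtracting $\Gamma$ replaces $Q^o$ by $Q^o-1$. Hence, by Lemma 7.1,

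$$\det\big(\Theta[\cdot](y)-\Gamma\big)=-\frac14+\frac{2\Theta^o(y)-1}4=\frac{\Theta^o(y)-1}2>0.$$

The form $\Theta[\cdot](y)-\Gamma$ is therefore definite for every $y>0$, and by continuity its sign does not depend on $y$. For a solution with $g_0=1$, (4.3) gives $p\sim-1/y$ as $y\to0_+$. Thus $\Theta[f](y)\ge-\mathsf cp\to+\infty$, and the form is positive definite. ∎
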